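# The S-transform of a ∗-distribution and the Brown measure of a product of free operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an S-transform for joint distributions, including ∗-distributions. It identifies the group of ⊠-invertible distributions with an explicit group of substitutions, and traces correspond to the substitutions that preserve diagonal blocks. For one non-normal operator this leads to a scalar, commutative transform in three real variables, which linearizes free multiplication of the laws of all |x−λ|. We deduce that the Brown measure and the pseudospectra of a product of ∗-free operators do not depend on the order of the factors. We also prove a law of large numbers for eigenvalues. For any bounded x with |x| non-scalar, the rescaled Brown measure of a product of n free copies of x converges to the Haagerup–Larsen measure.

## 1. Introduction

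### Previous results

Voiculescu's S-transform [V] satisfies $S_{ab}=S_aS_b$ for free $a,b$. Seeking a version for $k$-tuples, Mastnak and Nica [MN] introduced the LS-transform, which is additive on pairs of distributions that commute under $\boxtimes$. Friedrich and McKay [FM] obtained faithful representations of the convolution group from the theory of affine group schemes. Dykema [D] proved a twisted product formula for the operator-valued S-transform; see also [ER].

In all these works every coordinate is multiplied in the same order. They do not cover ∗-distributions, because $(ab)^*=b^*a^*$. Yet the ∗-distribution is what determines the Brown measure [B], the analogue of the eigenvalue distribution.

Brown measures of products are known explicitly for R-diagonal factors [HL] and in special models such as free multiplicative Brownian motion [DHK]. For general factors, Burda, Janik and Nowak [BJN] derived non-commutative $2\times2$ matrix equations by diagrammatic methods. Belinschi, Śniady and Speicher [BSS] gave a matrix fixed-point algorithm, whose size grows with the number of factors. The law of large numbers for the *singular values* of long free products is due to Tucci [T] and Haagerup–Möller [HM]; see also Kargin [K].

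To my knowledge, neither a commutative linearization nor an eigenvalue law of large numbers was known for general factors.

### Joint distributions

Fix a partition $\{1,\dots,k\}=I_+\sqcup I_-$. If $(a_i)$ and $(b_i)$ are free tuples with distributions $\mu$ and $\nu$, let $\mu\boxtimes\nu$ be the distribution of the tuple with entries $a_ib_i$ for $i\in I_+$ and $b_ia_i$ for $i\in I_-$. The case $I_-=\emptyset$ is that of [MN]. Placing the adjoints in $I_-$ gives the convolution of ∗-distributions.

Write $\mu_{i_0\dots i_n}=\mu(X_{i_0}\cdots X_{i_n})$. Call $\mu$ *nondegenerate* if all $\mu_i\ne0$, and $\mu_{ij}\neq0$ whenever $i,j$ have opposite signs. These particular moments multiply under $\boxtimes$, so every invertible distribution is nondegenerate.

Let $e_1,\dots,e_k$ be orthogonal idempotents with sum $1$, and let $W$ be a free indeterminate. Let $\mathcal P$ be the algebra of formal series
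$$f=\sum f_{i_0\dots i_n}\langle i_0\dots i_n\rangle,\qquad \langle i_0\dots i_n\rangle=e_{i_0}We_{i_1}\cdots We_{i_n},$$
graded by the degree in $W$. Let $J$ be the ideal of series with no term of degree $0$. Put
$$p=\sum_{i\in I_+}e_i,\qquad q=1-p,\qquad Z=W-q .$$
For $Z'\in -q+J$, write $f[Z']$ for the result of substituting $Z'$ for $Z$ in $f$. For a unit $S\in\mathcal P$ put $\Phi_S=S^{-1}ZS$. Let $\Gamma$ be the set of units for which $f\mapsto f[\Phi_S]$ is bijective, with the product
$$S\circledast S'=S'\cdot S[\Phi_{S'}].$$
For a tuple $(a_i)$ in $(\mathcal A,\varphi)$ with distribution $\mu$, put $\mathbf a=\sum a_ie_i$, $\alpha=q+p\mathbf a$ and $\beta=p+q\mathbf a$. Let $E$ apply $\varphi$ to each coefficient.

**Theorem A.** *For nondegenerate $\mu$, there is a unique unit $S=S_\mu\in\mathcal P$ with*
$$E\Big[(S\alpha-\beta)\big((1+Z)\beta-ZS\alpha\big)^{-1}\Big]=0. \tag{1}$$
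*The nondegenerate distributions form a group under $\boxtimes$, and $\mu\mapsto S_\mu$ is an isomorphism onto $(\Gamma,\circledast)$.*

For $I_-=\emptyset$ the product formula is a specialization of Dykema's. If also $k=1$, then $S_\mu$ is Voiculescu's transform.

**Theorem B.** *(i) A nondegenerate $\mu$ is a trace if and only if $e_i\Phi_{S_\mu}e_i=e_iZe_i$ for every $i$.*

*(ii) Let $I_-=\emptyset$ and all $\mu_i=1$. Let $\ell\in J$ have the same coefficients as $LS_\mu$, and let $S_t$ be the S-transform of the distribution with LS-transform $t\,LS_\mu$. Then, with $\Phi_t=\Phi_{S_t}$,*
$$\dot S_t=-S_t\,\ell[\Phi_t],\qquad \dot\Phi_t=\ell[\Phi_t]\,\Phi_t-\Phi_t\,\ell[\Phi_t].$$
*The traces with all means $1$ form a subgroup. Up to a central summand of dimension $k+1$, its Lie algebra is the completed Goldman Lie algebra of a disc with $k$ holes.*

For $k=1$, part (ii) reduces to the formula $LS_\mu=-z\log S_\mu$ of [MN].

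### Non-normal operators

Generic $2\times2$ matrices with the same spectrum and the same diagonal are conjugate by a diagonal matrix. Theorem B(i) therefore suggests that, for the pair $(x,x^*)$, the twist in $\circledast$ can be removed on $2\times2$ matrices. We prove a global analytic form of this.

Let $(\mathcal M,\tau)$ be a von Neumann algebra with a faithful normal tracial state, and let $x\in\mathcal M$ be non-scalar. For $\mathbf z=(\lambda,\varepsilon)\in\mathbb H:=\mathbb C\times(0,\infty)$ put
$$w=|\lambda|^2+\varepsilon,\qquad K=\big((x-\lambda)^*(x-\lambda)+\varepsilon\big)^{-1},$$
$$r=\tau(K),\qquad t=\tau(xK),\qquad s=\tau(x^*xK),\qquad v=rs-|t|^2>0 .$$
The arguments of the transform are
$$y=wr-\lambda\bar t\in\mathbb C,\qquad u=\varepsilon rs>0 .$$
Put $\rho=\sqrt{(\operatorname{Re}y-\frac12)^2+u}$. Define $N>0$ and two points $\Theta,\Xi$ of the open unit disc by
$$N=\frac sr,\qquad \frac{2\Theta}{1-|\Theta|^2}=\frac{\sqrt{rs}}{\rho}\Big(\frac tv-\lambda\Big),\qquad \frac{2\Xi}{1-|\Xi|^2}=\frac{\sqrt{rs}}{\rho}\,\bar\lambda . \tag{2}$$

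**Theorem C.** *Let $x_1,\dots,x_n$ be ∗-free and non-scalar, let $P=x_1\cdots x_n$, and let $\mathbf z\in\mathbb H$. There are $\mathbf z_1,\dots,\mathbf z_n\in\mathbb H$ such that*
$$y_j=y,\quad u_j=u,\qquad N=\prod_iN_i,\qquad \Theta=\prod_i\Theta_i,\qquad \Xi_j=\Xi\prod_{i\ne j}\Theta_i .$$
*Here unindexed quantities belong to $(P,\mathbf z)$, and those with index $j$ belong to $(x_j,\mathbf z_j)$.*

**Theorem D.** *(i) If $x$ is non-scalar and $\tau(x)\ne0$, then $(y,u)$ are coordinates for large $w$. So $N_x$ and $\Theta_x$ define germs of functions of $(y,u)$ at $(1,0^+)$. These germs determine, and are determined by, the laws of $|x-\lambda|$, $\lambda\in\mathbb C$. For ∗-free $a,b$ of this kind,*
$$N_{ab}=N_aN_b,\qquad \Theta_{ab}=\Theta_a\Theta_b .$$

*(ii) For arbitrary ∗-free $x_1,\dots,x_n\in\mathcal M$ and every $\lambda$, the law of $|x_{\pi(1)}\cdots x_{\pi(n)}-\lambda|$ does not depend on the permutation $\pi$. Hence the Brown measure, the spectrum and the resolvent norms of the product do not depend on $\pi$.*

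The ∗-distribution itself does depend on the order; see the example in Section 5.

Now suppose that $x^*x$ is non-scalar, and let $\beta_0$ be the trace of its kernel projection. Let $\nu_x$ be the rotation-invariant probability measure on $\mathbb C$ with
$$\nu_x(\{0\})=\beta_0,\qquad \nu_x\big\{|z|\le S_{x^*x}(\beta-1)^{-1/2}\big\}=\beta\quad(\beta_0<\beta<1).$$
By [HL, Theorem 4.4], this is the Brown measure of the R-diagonal element with modulus $|x|$.

**Theorem E.** *Let $x_1,x_2,\dots$ be ∗-free copies of $x$, where $x^*x$ is non-scalar. The image of the Brown measure of $x_1\cdots x_n$ under $Re^{i\phi}\mapsto R^{1/n}e^{i\phi}$ converges weakly to $\nu_x$.*

By [T, HM], the radial part of $\nu_x$ is also the limit law of $|x_1\cdots x_n|^{1/n}$. So eigenvalues and singular values have the same exponential growth rates, and the phases of the eigenvalues equidistribute. No invariance, invertibility or mean condition is needed. For example, $x$ may be a projection or a positive operator.

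## 2. Proof of Theorem A

Write $f^{(n)}$ for the part of $f$ of degree $n$. A substitution $W\mapsto\omega\in J$ acts diagonally on the associated graded space. It is therefore bijective exactly when all $\omega_{ij}\neq0$.

We have $\Phi_{S\circledast S'}=\Phi_S[\Phi_{S'}]$. It follows that $\Gamma$ is closed under $\circledast$ and that $\circledast$ is associative. For $S'\in\Gamma$, the solution of $S[\Phi_{S'}]=S'^{-1}$ is a left inverse. It lies in $\Gamma$ because $\Phi_S[\Phi_{S'}]=Z$. Thus $\Gamma$ is a group.

Comparing degree-one terms in $S\Phi_S=ZS$ gives
$$(\Phi_S)_{ij}=\big(S_j+(q_j-q_i)S_{ij}\big)/S_i , \tag{3}$$
where $q_i=0$ on $I_+$ and $q_i=1$ on $I_-$.

**Existence and uniqueness.** The denominator in (1) has degree-zero part $D=p+qS^{(0)}$, which is invertible. In degree zero, (1) says that $S_i=1/\mu_i$ on $I_+$ and $S_i=\mu_i$ on $I_-$.

In degree $n\geq1$, the unknown $S^{(n)}$ enters through
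$$E\Big[\big(1-(S^{(0)}\alpha-\beta)D^{-1}q\big)S^{(n)}\alpha D^{-1}\Big]=D^{-1}E[\beta S^{(n)}\alpha]D^{-1}.$$
The map $f\mapsto E[\beta f\alpha]$ multiplies the block $e_ife_j$ by $\mu_j$, $1$, $\mu_{ij}$, $\mu_i$ when $(i,j)$ has signs $(+,+)$, $(+,-)$, $(-,+)$, $(-,-)$ respectively. These numbers are nonzero, so (1) determines $S$ recursively.

**Bijectivity.** For any unit $S$ put $Y=1+Z$ and
$$C=Yp-ZSq,\qquad h=(Sp-q)^{-1}(p-Sq),\qquad \omega=C^{-1}(ZSp-Yq)\in J .$$
For every $b$ we have
$$S(q+pb)-(p+qb)=(Sp-q)(b-h),\qquad Y(p+qb)-ZS(q+pb)=C(1-\omega b). \tag{4}$$
So (1) is equivalent to $E[(\mathbf a-h)(1-\omega\mathbf a)^{-1}]=0$. In terms of the moment series
$$M_\mu(W)=E[\mathbf a(1-W\mathbf a)^{-1}]=\sum\mu_{i_0\dots i_n}\langle i_0\dots i_n\rangle,$$
this reads
$$M_\mu(\omega)=h(1-\omega h)^{-1}. \tag{5}$$

For the four sign patterns, in the order above, $\omega_{ij}$ equals $S_j$, $-1$, $(\Phi_S)_{ij}$, $-1/S_i$. Hence $W\mapsto\omega$ is bijective when $S\in\Gamma$, and then (5) has exactly one solution $\mu$.

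In degree one, (5) says $\mu_{ij}\omega_{ij}=h_{ij}+h_ih_j\omega_{ij}$. Here $h_{ij}=-S_{ij}/S_i$ for signs $(+,-)$, and $h_{ij}=S_{ij}/S_j$ for signs $(-,+)$. By (3),
$$\mu_{ij}=(\Phi_S)_{ij}\ \text{ for }(+,-),\qquad \mu_{ij}(\Phi_S)_{ij}=1\ \text{ for }(-,+).$$
So, for any pair $(\mu,S)$ satisfying (1), $\mu$ is nondegenerate if and only if $S\in\Gamma$. This proves bijectivity.

**Multiplicativity.** We use centred resolvents, as Haagerup [H] and Dykema [D] do. Extend $\mu$ and $\nu$ linearly to the group algebra of the free group, and take the free product. This realizes them by free tuples $(a_i)$, $(b_i)$ of invertible elements.

Put $X_a=\alpha\beta^{-1}=p\mathbf a+q\mathbf a^{-1}$, and define $X_b$ likewise. The corresponding element for the product tuple is $X_aX_b$. With
$$c(U)=(U-1)\big(1-Z(U-1)\big)^{-1},$$
equation (1) says $E\,c(SX_a)=0$. Set
$$U_1=S_\nu\, S_\mu[\Phi_{S_\nu}]\,X_aS_\nu^{-1},\qquad U_2=S_\nu X_b,\qquad c_j=c(U_j).$$
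Then $Ec_2=0$. Substituting $\Phi_{S_\nu}$ in (1) and conjugating by $S_\nu$ gives $Ec_1=0$.

Let $R=(1-Z(U_1U_2-1))^{-1}$, $f_1=(U_1-1)U_2R$ and $f_2=(U_2-1)R$. Then
$$c(U_1U_2)=f_1+f_2,\qquad R=1+Z(f_1+f_2),\qquad U_2R=R+f_2 .$$
Consequently
$$f_1=c_1(1+Yf_2),\qquad f_2=c_2(1+Zf_1).$$
Iteration converges formally, since $Y^{(0)}Z^{(0)}=-pq=0$ and degree-zero elements commute with $p$ and $q$. It expresses $f_1+f_2$ as a sum of alternating products of $c_1$ and $c_2$. Each has expectation zero by freeness. Since $U_1U_2=(S_\mu\circledast S_\nu)X_aX_b$, uniqueness gives $S_{\mu\boxtimes\nu}=S_\mu\circledast S_\nu$. ∎

## 3. Proof of Theorem B

**(i)** Taking $b=h$ in (4) gives $S(q+ph)=p+qh=C(1-\omega h)$. Also $C(p-\omega q)=Y$ and $C(\omega p-q)=ZS$. Therefore
$$1+Z=(p+qh)(1-\omega h)^{-1}(p-\omega q),\qquad \Phi_S=(q+ph)(1-\omega h)^{-1}(\omega p-q). \tag{6}$$
Write $M=M_\mu(\omega)$. By (5), $(1-\omega h)^{-1}=1+\omega M$. For $i$ of either sign, (6) now gives
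$$e_i(\Phi_S-Z)e_i=e_i(M\omega-\omega M)e_i .$$
Undo the bijective substitution $W\mapsto\omega$. For a word $\mathbf j$, the coefficient of $\langle i\,\mathbf j\,i\rangle$ on the right becomes $\mu_{i\mathbf j}-\mu_{\mathbf ji}$. These all vanish exactly when $\mu$ is a trace.

**(ii)** By [MN], the distributions $\mu^t$ with LS-transform $t\,LS_\mu$ form a one-parameter group. Their free cumulants of order at least two are polynomials in $t$ of the form $t\ell_{\mathbf j}+O(t^2)$. The same is then true of their centred moments.

Equation (1) reads $\sum_{n\ge0}E[V(ZV)^n]=0$ with $V=S_t\mathbf a-1$. Its first-order term gives $S_t=1-t\ell+O(t^2)$. Differentiating $S_{t+\delta}=S_\delta\circledast S_t$ at $\delta=0$ gives both differential equations.

By (i), the traces form a subgroup. If $\mu$ is a trace, then so is $\mu^t$ for integer $t$, and hence for all $t$ by polynomiality. So $\mu$ is a trace if and only if $e_i(\ell Z-Z\ell)e_i=0$ for all $i$. This says that the coefficients of $\ell$ are cyclically invariant.

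Associate to a cyclic word the function $\operatorname{Tr}(e_{i_1}Z\cdots e_{i_n}Z)$ of a block matrix $Z$. Its gradient for the trace pairing is the sum of $\langle\mathbf j\rangle$ over the rotations $\mathbf j$ of the word. Thus $\nabla$ identifies series of cyclic words of length at least two with the cyclically invariant elements of $J$.

The Lie bracket of $\circledast$ is
$$[\![f,g]\!]=gf-fg+\delta_gf-\delta_fg,$$
where $\delta_g$ is the derivation with $\delta_gZ=Zg-gZ$ and $\delta_ge_i=0$. Put $\{A,B\}=\operatorname{Tr}(Z[\nabla A,\nabla B])$. Differentiating, and using the symmetry of the Hessians, gives $\nabla\{A,B\}=-[\![\nabla A,\nabla B]\!]$. Matrix evaluations separate polynomials in $\mathcal P$, so $-\nabla$ is an isomorphism of Lie algebras.

On cyclic words, $\{A,B\}=\sum(|i\,\mathbf j'\mathbf j|-|i\,\mathbf j\,\mathbf j'|)$, summed over rotations $i\mathbf j$ of $A$ and $i\mathbf j'$ of $B$ with the same first letter. This is the Kirillov–Kostant–Souriau necklace bracket. By the theorem of Kawazumi–Kuno and Massuyeau–Turaev (see [AKKN]), the completed space of all cyclic words with this bracket is isomorphic to the completed Goldman Lie algebra of a disc with $k$ holes. The words of length at most one span the central summand. ∎

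## 4. Proof of Theorem C

The remaining sections are logically independent of Sections 2 and 3. They are guided by (6), evaluated on $2\times2$ matrices with $\omega=\Lambda^{-1}$. From now on $p=\operatorname{diag}(1,0)$, $q=\operatorname{diag}(0,1)$ and $\mathbf x=\operatorname{diag}(x,x^*)$, and $E$ applies $\tau$ entrywise.

### 4.1. One operator

From $\tau(K^{-1}K)=1$ we get $wr-2\operatorname{Re}(\lambda\bar t)+s=1$. Hence
$$y=1-s+\bar\lambda t,\qquad 2\operatorname{Re}y-1=wr-s,\qquad |t-\lambda v|^2+\varepsilon v^2=(r-v)(s-wv). \tag{7}$$
Since $K\ge(\|x\|+\sqrt w)^{-2}$ and $v=r\min_{c\in\mathbb C}\|(x-c)K^{1/2}\|_2^2$, we have
$$v\ge \frac{r\,\|x-\tau(x)\|_2^2}{(\|x\|+\sqrt w)^2}>0,\qquad s\ge\frac{\|x\|_2^2}{(\|x\|+\sqrt w)^2}. \tag{8}$$

Call $\Lambda=\begin{pmatrix}\lambda&i\eta\\ i\eta'&\bar\lambda\end{pmatrix}$ *admissible* if $\eta,\eta'>0$. It then lies over the point $(\lambda,\eta\eta')\in\mathbb H$. Direct inversion gives
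$$G_x(\Lambda):=E(\Lambda-\mathbf x)^{-1}=\begin{pmatrix}\bar\lambda r-\bar t&-i\eta r\\-i\eta' r&\lambda r-t\end{pmatrix},$$
with determinant $|\lambda r-t|^2+\varepsilon r^2=r-v>0$. Hence
$$h=h_x(\Lambda):=\Lambda-G_x(\Lambda)^{-1}=\frac1{r-v}\begin{pmatrix}t-\lambda v&-i\eta v\\-i\eta' v&\overline{t-\lambda v}\end{pmatrix}. \tag{9}$$

For any pair of matrices $(\Lambda,h)$ with $\Lambda-h$ invertible, define
$$Y^R=(p+qh)(\Lambda-h)^{-1}(\Lambda p-q),\qquad Y^L=1+(q+ph)(\Lambda-h)^{-1}(p-\Lambda q).$$
For $h$ as in (9), the relation $hG_x=\Lambda G_x-1$ and (7) give
$$Y^R=\begin{pmatrix}y&i\eta r\\-i\eta's&1-\bar y\end{pmatrix},\qquad Y^L=\begin{pmatrix}y&i\eta s\\-i\eta'r&1-\bar y\end{pmatrix}=dY^Rd^{-1}, \tag{10}$$
where $d=\operatorname{diag}(N^{1/2},N^{-1/2})$. Let $H$ be the traceless part of $Y^R$. Its eigenvalues are $\pm\rho$.

We use the transfer matrix of scattering theory,
$$T(h)=(q+ph)(p+qh)^{-1}=\frac1{h_{22}}\begin{pmatrix}\det h&h_{12}\\-h_{21}&1\end{pmatrix}\qquad(h_{22}\ne0).$$
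One checks that $(p-\Lambda q)T(\Lambda)=\Lambda p-q$, and hence
$$(p-\Lambda q)\big(T(\Lambda)-T(h)\big)(p+qh)=\Lambda-h .$$
So, whenever both transfer matrices exist,
$$Y^R=1+\big(T(\Lambda)-T(h)\big)^{-1}T(h),\qquad Y^L=1+T(h)\big(T(\Lambda)-T(h)\big)^{-1}. \tag{11}$$

**Lemma 1.** *Let $h=h_x(\Lambda)$. The matrix $F=d^{-1}T(h)$ is defined when $\Theta\neq0$, and $F'=T(\Lambda)^{-1}d$ is defined when $\Xi\ne0$. They act on $\ker(H-\rho)$ as multiplication by $\Theta$ and $\Xi$ respectively.*

*Proof.* By (7), (9) and (10), both matrices have the form $(c-H)/\bar\gamma$. The parameters are
$$c=\frac{r(s-wv)+s(r-v)}{2v},\quad \gamma=\sqrt{rs}\Big(\frac tv-\lambda\Big)\qquad\text{for }F,$$
$$c=\frac{wr+s}2,\quad \gamma=\sqrt{rs}\,\bar\lambda\qquad\text{for }F'.$$
In both cases (7) gives $c>0$ and $c^2-\rho^2=|\gamma|^2$. The eigenvalue on $\ker(H-\rho)$ is therefore $\theta=\gamma/(c+\rho)$. It satisfies $|\theta|<1$ and $2\theta/(1-|\theta|^2)=\gamma/\rho$, which is (2). ∎

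By (11), $(Y^R)^{-1}=1-F'F$. Thus, when $\Xi\Theta\ne0$,
$$\Xi\,\Theta=1-\big(\tfrac12+\rho+i\operatorname{Im}y\big)^{-1}. \tag{12}$$

### 4.2. Subordination for a product

We use the following case of [BMS, Theorem 2.2]. Let $X_1,X_2$ be self-adjoint and free over $M_4(\mathbb C)$, and let $B\in M_4(\mathbb C)$ have $\operatorname{Im}B>0$. Then there are matrices $B_1,B_2$ with $\operatorname{Im}B_j\ge\operatorname{Im}B$ and
$$E(B-X_1-X_2)^{-1}=E(B_j-X_j)^{-1}=(B_1+B_2-B)^{-1}\qquad(j=1,2).$$

Let $a,b$ be ∗-free and non-scalar. Then $ab$ is non-scalar, since $\|ab\|_2=\|a\|_2\|b\|_2>|\tau(ab)|$.

**Lemma 2.** *For admissible $\Lambda$ there are admissible $\Lambda_a,\Lambda_b$ with the following properties. Write*
$$h_a=h_a(\Lambda_a)=\begin{pmatrix}m_a&-i\kappa_a\\-i\kappa_a'&\bar m_a\end{pmatrix},$$
*and similarly $h_b=h_b(\Lambda_b)$. Put $\Delta_b=|m_b|^2+\kappa_b(\kappa_b'+\eta')$ and $\Delta_a=|m_a|^2+\kappa_a'(\kappa_a+\eta)$. Then $\Delta_a,\Delta_b>0$ and*
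$$\begin{aligned}
\Lambda_a&=p\Lambda q+\frac1{\Delta_b}\begin{pmatrix}\lambda\bar m_b&i|\lambda|^2\kappa_b\\ i(\kappa_b'+\eta')&\bar\lambda m_b\end{pmatrix},\\
\Lambda_b&=q\Lambda p+\frac1{\Delta_a}\begin{pmatrix}\lambda\bar m_a&i(\kappa_a+\eta)\\ i|\lambda|^2\kappa_a'&\bar\lambda m_a\end{pmatrix},\\
h_{ab}(\Lambda)&=ph_aq+qh_bp+\frac1{1+\kappa_a'\kappa_b}\begin{pmatrix}m_am_b&-i|m_a|^2\kappa_b\\-i|m_b|^2\kappa_a'&\bar m_a\bar m_b\end{pmatrix}.
\end{aligned} \tag{13}$$

*Proof. Step 1: linearization.* Put
$$\mathcal L=\begin{pmatrix}0&i\eta&\lambda&0\\0&0&0&1\\1&0&0&0\\0&\bar\lambda&i\eta'&0\end{pmatrix}.$$
In the system $(\mathcal L-\mathbf a\oplus\mathbf b)\xi=\zeta$, the middle rows say $\xi_4=a^*\xi_2+\zeta_2$ and $\xi_1=b\xi_3+\zeta_3$. The outer rows then become
$$\big(\Lambda-\operatorname{diag}(ab,(ab)^*)\big)\binom{\xi_3}{\xi_2}=\binom{\zeta_1+a\zeta_3}{\zeta_4+b^*\zeta_2}. \tag{14}$$
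So $\mathcal G=E(\mathcal L-\mathbf a\oplus\mathbf b)^{-1}$ exists. Its submatrix with rows $(3,2)$ and columns $(1,4)$ is $G_{ab}(\Lambda)$.

Let $\mathcal J$ be the permutation matrix of $(12)(34)$. Then $(\mathbf a\oplus0)\mathcal J$ and $(0\oplus\mathbf b)\mathcal J$ are self-adjoint and free over $M_4(\mathbb C)$. Also $\operatorname{Im}(\mathcal{LJ})=\operatorname{diag}(\eta,0,0,\eta')$. For $\zeta\in\mathbb C^4$ it follows that
$$-\operatorname{Im}(\zeta^*\mathcal{JG}\zeta)=\eta\|\xi_2\|_2^2+\eta'\|\xi_3\|_2^2 .$$
If this vanishes, (14) forces $\zeta=0$, because $a$ and $b$ are non-scalar. Hence $\mathcal G$ and its two diagonal $2\times2$ blocks $\mathcal G_a,\mathcal G_b$ are invertible.

*Step 2: regularization.* For $\delta>0$, replace $\mathcal L$ by $\mathcal L_\delta=\mathcal L+i\delta\mathcal J$. The subordination theorem gives $\omega_1,\omega_2$ with $\operatorname{Im}(\omega_j\mathcal J)\ge\operatorname{Im}(\mathcal L_\delta\mathcal J)$ and
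$$\mathcal G_\delta=E(\omega_1-\mathbf a\oplus0)^{-1}=E(\omega_2-0\oplus\mathbf b)^{-1}=(\omega_1+\omega_2-\mathcal L_\delta)^{-1}.$$
Let $\Lambda_a^\delta$ be the Schur complement of the lower right block in $\omega_1$, and put $h_a^\delta=\Lambda_a^\delta-G_a(\Lambda_a^\delta)^{-1}$. The block inversion formula is affine in $(\Lambda_a^\delta-\mathbf a)^{-1}$. So the upper left block of $\mathcal G_\delta$ is $G_a(\Lambda_a^\delta)$, and $\mathcal G_\delta^{-1}=\omega_1-h_a^\delta\oplus0$. Doing the same for $b$, we obtain
$$\mathcal G_\delta^{-1}=\mathcal L_\delta-h_a^\delta\oplus h_b^\delta,\qquad h_a^\delta\oplus0=\mathcal L_\delta-\omega_2,\qquad 0\oplus h_b^\delta=\mathcal L_\delta-\omega_1 .$$

*Step 3: the limit $\delta\to0$.* We have $\mathcal G_\delta\to\mathcal G$. By Step 1, the matrices $h_a^\delta,h_b^\delta,\Lambda_a^\delta,\Lambda_b^\delta$ converge. Their limits satisfy
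$$\mathcal G^{-1}=\mathcal L-h_a\oplus h_b,\qquad \Lambda_a=h_a+\mathcal G_a^{-1},\qquad\Lambda_b=h_b+\mathcal G_b^{-1},$$
and $\operatorname{Im}\big((h_a\oplus h_b)\mathcal J\big)\le0$.

Let $\Sigma=\operatorname{diag}(1,-1,1,-1)$. The relation $\Sigma A^*\Sigma=-A$ holds for $A=\mathcal{LJ}$ and for $A=(\mathbf a\oplus\mathbf b)\mathcal J$. It is preserved by differences, inverses and $E$. So $h_a$ and $h_b$ have the stated form, with all $\kappa$'s real and nonnegative.

The diagonal blocks of $\mathcal G^{-1}$ are invertible because those of $\mathcal G$ are. Their determinants are $\Delta_a$ and $\Delta_b$, which are therefore positive. Taking Schur complements in $\mathcal L-h_a\oplus h_b$ gives the first two lines of (13). These show that $\Lambda_a$ and $\Lambda_b$ are admissible. By continuity, $h_a=h_a(\Lambda_a)$ and $h_b=h_b(\Lambda_b)$.

Finally, eliminate $\xi_1$ and $\xi_4$ from $(\mathcal L-h_a\oplus h_b)\xi=\zeta$ with $\zeta_2=\zeta_3=0$. This computes $G_{ab}(\Lambda)^{-1}$ and gives the third line. ∎

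### 4.3. Removing the twist

Multiplying matrices in (13) gives
$$T(h_{ab})=T(h_a)T(h_b),\qquad T(\Lambda_a)=T(\Lambda)T(h_b)^{-1},\qquad T(\Lambda_b)=T(h_a)^{-1}T(\Lambda). \tag{15}$$
These hold when $m_am_b\ne0$, $\lambda m_b\ne0$ and $\lambda m_a\neq0$ respectively.

Suppose that $\lambda m_am_b\ne0$. Write $T_a=T(h_a)$, $T_b=T(h_b)$ and $D=(T(\Lambda)-T_aT_b)^{-1}$. By (11),
$$Y^R_{ab}=Y_b^R,\qquad Y_b^L=Y_a^R,\qquad Y_a^L=Y^L_{ab}, \tag{16}$$
the three common values being $1+DT_aT_b$, $1+T_bDT_a$ and $1+T_aT_bD$. This derivation uses only the formulas (13). Both sides of (16) are continuous in the parameters $\lambda,m_a,m_b$ of those formulas, so (16) also holds when $\lambda m_am_b=0$.

By (10) and (16), the three operators have the same $y$. They also have the same $u$, which is the product of the off-diagonal entries. The upper right entries give $N_{ab}=N_aN_b$, that is, $d_{ab}=d_ad_b$. Moreover $H_{ab}=H_b=d_b^{-1}H_ad_b$. Now (15) becomes
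$$F_{ab}=(d_b^{-1}F_ad_b)F_b,\qquad d_b^{-1}F_a'd_b=F_bF'_{ab},\qquad F_b'=F'_{ab}(d_b^{-1}F_ad_b).$$
Restricting to $\ker(H_b-\rho)$ and applying Lemma 1 gives
$$\Theta_{ab}=\Theta_a\Theta_b,\qquad \Xi_a=\Xi_{ab}\Theta_b,\qquad \Xi_b=\Xi_{ab}\Theta_a .$$
Each identity is thereby proved when its right side is nonzero. When the right side vanishes, (13) shows that the left side does too.

This proves Theorem C for $n=2$. The general case follows by induction, taking $a=x_1\cdots x_{n-1}$ and $b=x_n$. ∎

## 5. Proof of Theorem D

**(i)** Use the coordinates $\lambda'=\lambda/w$ and $\varepsilon'=\varepsilon/w^2$, so that $1/w=|\lambda'|^2+\varepsilon'$. Then
$$wK=\big(1-\bar\lambda'x-\lambda'x^*+(|\lambda'|^2+\varepsilon')x^*x\big)^{-1}$$
is real analytic near $(\lambda',\varepsilon')=0$. By (7), up to terms of second order,
$$y=1+\tau(x)\bar\lambda'-\|x\|_2^2\,\varepsilon'+\cdots,\qquad u=\varepsilon'(wr)(ws)=\|x\|_2^2\,\varepsilon'+\cdots . \tag{17}$$
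If $\tau(x)\ne0$, this is a local diffeomorphism preserving the sign of the last coordinate. So the germs are defined. By (2), as $w\to\infty$ we have $\Xi\to0$ and $\Theta\to\tau(x)/\|x\|_2\ne0$.

For multiplicativity, it suffices to show that $w_j\to\infty$ in Theorem C when $w\to\infty$. We have $\Xi_j\to0$, $u\to0$ and $\rho\to\frac12$. By (2),
$$w_jr_js_j=|\lambda_j|^2r_js_j+u\to0 .$$
Also $w_jr_j-s_j\to1$ by (7). Hence $s_j\to0$, and (8) gives $w_j\to\infty$.

Next we invert the transform. For large $w$, (12) holds also at $\lambda=0$, by continuity. Thus $(y,u,N,\Theta)$ determines $\Xi$, and then $\sqrt{rs}\,\bar\lambda$ by (2). We now know
$$wr\cdot s=rs|\lambda|^2+u\qquad\text{and}\qquad wr-s=2\operatorname{Re}y-1 .$$
These determine $s>0$, then $r=s/N$, and finally $\lambda$ and $\varepsilon$. So the germs determine $r$ on an open subset of $\mathbb H$, and hence everywhere by real analyticity. The function $r(\lambda,\cdot)$ is the Stieltjes transform of the law of $|x-\lambda|^2$.

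Conversely, these laws determine $L_\varepsilon(\lambda)=\tau\log(|x-\lambda|^2+\varepsilon)$, and
$$\partial_\varepsilon L_\varepsilon=r,\qquad \partial_\lambda L_\varepsilon=\bar\lambda r-\bar t. \tag{18}$$
They therefore determine $r$ and $t$, then $s$ by (7), and so the germs.

**(ii)** Scalar factors can be pulled out. If the remaining factors have nonzero traces, apply (i). Otherwise replace each $x_j$ by $x_j+\delta$ and let $\delta\to0$; the moments of $|P-\lambda|^2$ are continuous in $\delta$.

The Brown measure is $\frac1{4\pi}\Delta L_0$, so it is determined by these laws. Since $\tau$ is a faithful trace, $\|(P-\lambda)^{-1}\|^{-1}$ is the minimum of the support of the law of $|P-\lambda|$, and this minimum is zero exactly on the spectrum. ∎

**Example.** Let $a\neq 0,1$ be a projection, and let $b$ be a semicircular element free from $a$. Put $B_j=ab^ja$. Then $\|x^2x^*\|_2^2$ equals $\tau(B_1^2B_2^2)$ for $x=ab$, and $\tau(B_1B_2B_1B_2)$ for $x=ba$. The difference is $\frac12\|B_1B_2-B_2B_1\|_2^2$. It is positive, because $B_1$ and $B_2-B_1^2=ab(1-a)ba$ are free and non-scalar in $a\mathcal Ma$. So $ab$ and $ba$ have different ∗-distributions.

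## 6. Proof of Theorem E

Put $P_n=x_1\cdots x_n$, and write $y^{(n)}$ for its function $y$.

For $x$ at $\lambda=0$ we have $y=\varepsilon r$ and $s=1-y$. As $\varepsilon$ increases, $y$ increases strictly from $\beta_0$ to $1$. Let $\varepsilon_\beta$ be the value at which $y=\beta$, and put
$$\sigma(\beta)=N_x(0,\varepsilon_\beta)=\varepsilon_\beta\,\frac{1-\beta}{\beta}=\frac1{S_{x^*x}(\beta-1)} .$$
The function $\sigma$ is continuous and bounded. It is strictly increasing, since $N=1/r-\varepsilon$ has derivative $\tau(K^2)/\tau(K)^2-1>0$. If $\beta_0>0$, then $\sigma(\beta)\to0$ as $\beta\downarrow\beta_0$.

The following lemma imposes no lower bound on $\varepsilon$. This is what allows us to control the Brown measure itself.

**Lemma 3.** *Let $n\to\infty$ along a subsequence, and let $\mathbf z=\mathbf z(n)\in\mathbb H$ satisfy $\operatorname{Re}y^{(n)}(\mathbf z)\to\beta\in(\beta_0,1)$. Then $w^{1/n}\to\sigma(\beta)$ and $n\operatorname{Im}y^{(n)}(\mathbf z)\to0$.*

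*Proof.* Take $\mathbf z_1,\dots,\mathbf z_n$ from Theorem C. By (17), the function $y$ of $x$ tends to $1$ as $w\to\infty$. So the $w_j$ are uniformly bounded for large $n$. By (8), $v_j\ge c\,r_j$ with a fixed $c>0$. We also have
$$\sqrt{s_j}=\|x_jK_j^{1/2}\|_2\le1+|\lambda_j|\sqrt{r_j},\qquad |t_j|\le\sqrt{r_js_j}. \tag{19}$$

*Step 1: if $j=j(n)$ and $|\lambda_j|^2r_j\to0$, then $\mathbf z_j\to(0,\varepsilon_\beta)$.*

By (19), $\lambda_j\bar t_j\to0$. Hence $\varepsilon_jr_j\to\beta$, and so $\gamma_j:=|\lambda_j|/\sqrt{\varepsilon_j}\to0$. The triangle inequality gives
$$(1+\gamma_j)^{-2}(x^*x+\varepsilon_j)\le|x-\lambda_j|^2+\varepsilon_j\le(1+\gamma_j)^2(x^*x+\varepsilon_j).$$
Thus $\varepsilon_j\tau\big((x^*x+\varepsilon_j)^{-1}\big)\to\beta$. It follows that $\varepsilon_j\to\varepsilon_\beta$ and $\lambda_j\to0$.

*Step 2: half of the points converge.*

Let $A_n$ consist of the $\lceil n/2\rceil$ indices with the largest $|\Theta_j|$, and let $m=\lfloor n/2\rfloor$. For $j\in A_n$, Theorem C gives $|\Xi_j|\le|\Theta_j|^m$. The function
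$$\psi(\theta)=\frac{2\theta}{1-\theta^2}=\frac1{\sinh(-\log\theta)}$$
is increasing on $[0,1)$ and satisfies $\psi(\theta^m)\le\psi(\theta)/m$. So (2) gives $m|\lambda_j|\le|t_j/v_j-\lambda_j|$. Therefore
$$(m-1)\,c\,|\lambda_j|\sqrt{r_j}\le\sqrt{s_j}\le1+|\lambda_j|\sqrt{r_j}.$$
By Step 1, $\mathbf z_j\to(0,\varepsilon_\beta)$ uniformly for $j\in A_n$. In particular $u\to\beta(1-\beta)>0$ and $\rho\to\frac12$. Moreover there is $\theta<1$ with $|\Theta_j|\le\theta$ for all $j\in A_n$ and all large $n$.

*Step 3: all of the points converge.*

Theorem C now gives $|\Xi_j|\le\theta^{n/2-1}$ for every $j$. By (2), $|\lambda_j|\sqrt{r_js_j}=O(\theta^{n/2})$ uniformly in $j$. Hence
$$|\operatorname{Im}y|\le|\lambda_jt_j|=O(\theta^{n/2}),\qquad |\lambda_j|^2r_j\le\frac{|\lambda_j|^2}{\varepsilon_j}=\frac{|\lambda_j|^2r_js_j}{u}\to0 .$$
By Step 1, $\mathbf z_j\to(0,\varepsilon_\beta)$ uniformly over all $j$. So $N^{1/n}=(\prod N_j)^{1/n}\to\sigma(\beta)$.

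Finally,
$$\frac wN+\frac Nw-2=\frac{(wr-s)^2}{wrs}\le\frac{(2\operatorname{Re}y-1)^2}{u}$$
is bounded. So $w^{1/n}\to\sigma(\beta)$ as well. ∎

**Convergence of $y^{(n)}$.** Fix $\beta\in(\beta_0,1)$ and $0<R<\sigma(\beta)<R'$. By Lemma 3, for large $n$ the function $\operatorname{Re}y^{(n)}-\beta$ has no zero on either of the connected sets $\{w\le R^n\}$ and $\{w\ge R'^n\}$. It is positive on the second set, by (17).

It is negative on the first set. Indeed, at $\lambda=0$ Theorem C gives $\lambda_j=0$ for all $j$, and hence $\varepsilon=\sigma(y)^n\,y/(1-y)$. So $y<\beta$ for small $\varepsilon$.

Let $I$ be the open interval $\{\frac12\log\sigma(\beta):\beta_0<\beta<1\}$, and let $Q:I\to(\beta_0,1)$ be the inverse of $\frac12\log\sigma$. The two sign statements, followed by Lemma 3, give
$$\operatorname{Re}y^{(n)}(e^{n\ell+i\phi},\varepsilon)\to Q(\ell),\qquad n\operatorname{Im}y^{(n)}(e^{n\ell+i\phi},\varepsilon)\to0 . \tag{20}$$
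The convergence is uniform for $\ell$ in compact subsets of $I$, for all $\phi$, and for $0<\varepsilon\le e^{2n\ell}$.

**Passage to the Brown measure.** For fixed $n$, the functions $L_\varepsilon$ of $P_n$ decrease to the locally integrable function $L_0$, and the Brown measure is $\frac1{4\pi}\Delta L_0$ [B]. By (18), $\lambda\partial_\lambda L_\varepsilon=y^{(n)}-\varepsilon r$. Since $0\le\varepsilon r\le L_\varepsilon-L_0$, the term $\varepsilon r$ tends to $0$ in $L^1_{\rm loc}$.

Let $\nu_n$ be the rescaled Brown measure. Let $f\in C_c^\infty(\mathbb C)$ have gradient compactly supported in the annulus $\Omega=\{z:\log|z|\in I\}$, and put $\tilde f(\ell,\phi)=f(e^{\ell+i\phi})$. Integration by parts in the coordinates $\lambda=e^{n\ell+i\phi}$ gives
$$\int f\,d\nu_n=-\frac1{2\pi}\lim_{\varepsilon\to0}\iint\Big(\partial_\ell\tilde f\,\operatorname{Re}y^{(n)}-n\,\partial_\phi\tilde f\,\operatorname{Im}y^{(n)}\Big)\,d\ell\,d\phi .$$
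By (20), as $n\to\infty$ this tends to
$$-\frac1{2\pi}\iint\partial_\ell\tilde f\;Q\,d\ell\,d\phi=\beta_0f(0)+\frac1{2\pi}\iint\tilde f\,dQ\,d\phi=\int f\,d\nu_x .$$

These test functions include all of $C_c^\infty(\Omega)$. When $\beta_0>0$, the inner radius of $\Omega$ is zero, so they also include cutoffs of arbitrarily small discs about $0$. The $\nu_n$ are probability measures, and $\nu_x(\Omega)+\nu_x(\{0\})=1$. Hence $\nu_n\to\nu_x$ weakly. ∎
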